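\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Rad}{\mathrm{Rad}}

\title{Undirected $f$-Fault Replacement Path\\ with Truly Subcubic Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $f$-fault replacement path ($f$FRP) problem, we are given a weighted graph and vertices $s,t$, and we ask for the $s$-$t$ distance under each failure of at most $f$ edges. Undirected 3FRP was solved in $\tO(n^3)$ time [Chi, Duan, Wang, Xie 2024], and the best bounds now known are $O(n^3\log n)$ for $f=3$ and $O(n^f)$ for $f\ge4$ [Harada \textcircled{r} Terao 2026]. Listing all the answers can take $\Omega(n^f)$ time.

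We show that in undirected graphs the $n^f$ barrier applies only to listing. For every constant $f$ and positive real weights, we deterministically construct, in $O(n^{3-\epsilon})$ time for some $\epsilon=\epsilon(f)>0$, an oracle that returns any answer in $O(1)$ time. The oracle works for all pairs $s,t$ at once and has size $O(n^{2+\delta})$ for any constant $\delta>0$. Earlier exact oracles with constant or polylogarithmic query time needed $n^{\Omega(f)}$ preprocessing time, and improving this was left open in [Duan and Ren 2022].

As a consequence, the whole output of undirected 3FRP can be listed in optimal $O(n^3)$ time. A short separate argument gives $O(n^3)$ time for directed 3FRP as well.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a weighted graph with $n$ vertices and $m$ edges. When a set $F$ of edges fails, a shortest $s$-$t$ path in $G-F$ is called a \emph{replacement path}. The \emph{$f$-fault replacement path} problem ($f$FRP) asks for its length for all $F$ with $|F|\le f$. A further failure matters only if it lies on the current replacement path, so the output is a list of $O(n^f)$ distances. For real weights, the following is known.

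\begin{itemize}
\item Undirected 1FRP takes $\tO(m)$ time~\cite{NPW01}, and directed 2FRP takes $\tO(n^3)$ time~\cite{VWX22}.
\item Chi, Duan, Wang and Xie~\cite{CDWX} solved undirected 3FRP in $\tO(n^3)$ time, and hence $f$FRP in $\tO(n^f)$ time for $f\ge3$. They also reduced all-pairs shortest paths (APSP) to undirected 2FRP. A converse reduction follows from work of Nogler and Vassilevska Williams~\cite{NV26}.
\item Harada \textcircled{r} Terao~\cite{HT26} obtained $O(n^3\log n)$ time for 3FRP and $O(n^f)$ time for $f\ge4$, even in directed graphs. For all pairs $s,t$ and $f\ge2$ their time is $O(n^{f+2})$.
\item APSP has a truly subcubic algorithm, as reported by Alman and Vassilevska Williams~\cite{AV26}. Chan, Itakura, Ma and Yu~\cite{CIMY26} made it deterministic for real weights.
\end{itemize}

For $f\ge3$, the length of the list rules out any polynomial improvement. But undirected replacement paths have a much shorter description. An \emph{$f$-failure distance sensitivity oracle} (DSO) returns the $u$-$v$ distance in $G-F$ for any $u,v$ and $|F|\le f$. For every constant $f$, Duan and Ren~\cite{DR22} gave one with $O(n^4)$ space and $O(1)$ query time. Its construction takes $n^{\Omega(f)}$ time, and they asked whether this can be improved. We show that less than cubic time is enough. All our algorithms are deterministic.

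\begin{theorem}\label{thm:main}
For every constant $f$ there is $\epsilon>0$ such that the following holds for every constant $\delta>0$. Given an undirected graph with positive real weights, an exact $f$-failure DSO with $O(n^{2+\delta})$ space and $O(1)$ query time can be constructed in $O(n^{3-\epsilon})$ time. It also reports a replacement path in $O(\log n)$ time plus $O(1)$ time per edge.
\end{theorem}

To our knowledge, no subcubic construction with polylogarithmic query time was known even for three failures and a single pair $s,t$. The space is nearly optimal, because $\Omega(n^2)$ is necessary for one pair and two failures~\cite{BGPV17}. By the reduction in~\cite{CDWX}, the theorem implies subcubic APSP, so our use of that algorithm is unavoidable. With the textbook $(\min,+)$-product in its place, our construction takes $O(n^{3+\delta})$ time for every constant $f$, which already answers the question of~\cite{DR22} for constant $f$. We note that $\epsilon$ is very small and decreases rapidly with $f$, and that the hidden constants are large.

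Querying the oracle gives the optimal bound for listing.

\begin{corollary}\label{cor:list}
In undirected graphs with positive real weights, 3FRP and 2-fault single-source replacement paths can be solved in $O(n^3)$ time. If the replacement paths have at most $\ell$ edges, then $f$FRP can be solved in $O(n^{3-\epsilon}+\ell^f)$ time.
\end{corollary}

Theorem~\ref{thm:main} extends to directed acyclic graphs, but our proof does not cover general directed graphs. There we remove the remaining logarithmic factor from~\cite{HT26} by carrying out their recursion with fast $(\min,+)$-products.

\begin{theorem}\label{thm:directed}
In directed real-weighted graphs without negative cycles, 3FRP can be solved in $O(n^3)$ time.
\end{theorem}

\paragraph{Other related work.}
For one failure, a DSO with $\tO(n^2)$ space and $O(1)$ query time can be built in $\tO(mn)$ time~\cite{DTCR08,BK09}. For two failures, $\tO(n^2)$ space and $O(\log n)$ query time are possible~\cite{DP09}. For undirected graphs with integer weights in $[1,M]$, Dey and Gupta~\cite{DG24} gave an $f$-failure DSO with $O(f^4n^2\log^2(nM))$ space and $(f\log(nM))^{O(f^2)}$ query time. Like~\cite{DR22}, it stores failure sets that maximize a distance, and these are found by enumeration. The algebraic oracles of~\cite{WY13,BS19} are built quickly for small integer weights, but their query times are polynomial in $n$. The oracles of~\cite{CCFK17} are $(1+\epsilon)$-approximate.

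\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the ideas and their origins. Sections~\ref{sec:regions} and~\ref{sec:cert} construct the two components of the oracle. Section~\ref{sec:speed} combines them to turn a slow oracle into a fast one. Section~\ref{sec:final} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:list}, and Section~\ref{sec:directed} proves Theorem~\ref{thm:directed}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Assumptions}

Except in Section~\ref{sec:directed}, $G$ is simple and undirected, has positive weights, and has vertex set $\{1,\dots,n\}$. We assume it is connected, since components can be treated separately. We work in the real RAM and measure space in words. The notation $O(\cdot)$ may hide a dependence on parameters declared to be constant, and $\tO(\cdot)$ also hides powers of $\log n$. Logarithms are in base 2 by default.

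We write $d(u,v)$ for the distance in $G$, $d_{G-F}(u,v)$ for the distance in $G-F$, and $\Ball(v,\rho)=\{w:d(v,w)\le\rho\}$. The length of a walk $P$ is $|P|$, and $\circ$ denotes concatenation. A walk \emph{avoids} an edge set if it uses none of its edges. To \emph{divide a walk into intervals} means to partition its vertex sequence into consecutive blocks. The edge between two blocks belongs to neither.

\subsection{Canonical Shortest Paths}

We use subcubic APSP in the following form, which is APSP on a graph with three layers.

\begin{theorem}[\cite{CIMY26}, building on \cite{AV26}]\label{thm:minplus}
There is a constant $0<\gamma\le1/2$ such that the $(\min,+)$-product of two $n\times n$ matrices over $\mathbb{R}\cup\{\infty\}$ can be computed deterministically in $O(n^{3-2\gamma})$ time.
\end{theorem}

A \emph{witness} of an entry of the product is a middle index attaining the minimum. The least witness of every entry can be found in $O(n^{3-\gamma})$ time. To do so, cut the matrices into blocks of side $\lceil\sqrt n\rceil$ and compute all $O(n^{3/2})$ block products. Then, for each entry, scan the first block that attains its minimum.

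The \emph{canonical path} $\pi(u,v)$ is the shortest $u$-$v$ path that maximizes $\sum 2^{-w}$, where $w$ ranges over its vertices. It is unique, since a shortest $u$-$v$ path is determined by its vertex set. Reversals and subpaths of canonical paths are canonical. Hence the canonical paths from $u$ form a tree $T_u$, and the common vertices of two canonical paths form a common subpath.

All the trees can be computed in $\tO(n^{3-\gamma})$ time. Compute the distance matrix by repeated squaring, set its diagonal to $\infty$, and square it with least witnesses. For each $u\ne v$, this finds the least interior vertex $w$ of any shortest $u$-$v$ path. If there is none, $\pi(u,v)$ is an edge. Otherwise $\pi(u,v)=\pi(u,w)\circ\pi(w,v)$, so $v$ has the same parent in $T_u$ and $T_w$. We fill in the parents in increasing order of distance.

We store depths, DFS intervals and jump pointers for the trees, in $\tO(n^2)$ space. We can then test in $O(1)$ time whether a vertex or an edge lies on $\pi(u,v)$, and find the $i$-th vertex of $\pi(u,v)$ in $O(\log n)$ time.

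An \emph{$L$-hitting set} is a vertex set that meets every canonical path with $L$ vertices. The standard greedy algorithm finds one of size $\tO(n/L)$ in $\tO(n^2L)$ time.

\subsection{Replacement Paths}

A \emph{piece} is a canonical path (possibly one vertex) or a single edge. A walk has \emph{rank at most $r$} if it is a concatenation of at most $r$ pieces, and we represent it by the list of these pieces. Its subwalks also have rank at most $r$.

\begin{theorem}[\cite{ABKCM02}]\label{thm:restoration}
In an undirected graph $G$ with positive weights, if $|F|\le f$, then every shortest path of $G-F$ is a concatenation of at most $f+1$ shortest paths of $G$ and at most $f$ edges.
\end{theorem}

\begin{corollary}\label{cor:rank}
If $|F|\le f$ and $u,v$ are connected in $G-F$, then some shortest $u$-$v$ path in $G-F$ has rank at most $2f+1$.
\end{corollary}
\begin{proof}
Subtract $\xi(2^{-a}+2^{-b})$ from the weight of each edge $(a,b)$. For small enough $\xi>0$, the canonical paths become the unique shortest paths of $G$, and a shortest path of $G-F$ for the new weights is also shortest for the old ones. Apply Theorem~\ref{thm:restoration} to the new weights.
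\end{proof}

\begin{lemma}\label{lem:intersect}
The common edges of two pieces form a subpath of each. After $\tO(n^{8/3})$ preprocessing time, this subpath can be located in $O(n^{2/3})$ time.
\end{lemma}
\begin{proof}
If one piece is an edge, a membership test suffices. For canonical paths, take an $\lceil n^{2/3}\rceil$-hitting set $C'$. There are $\tO(n^{4/3})$ pairs of canonical paths with all ends in $C'$, and we tabulate the ends of each intersection in $O(n)$ time. All but $O(n^{2/3})$ vertices of a canonical path lie between its first and last vertex in $C'$. Given two paths, we test these exceptional vertices of each against the other path, and look up the intersection of the middle parts. The first and last common vertices found are the answer.
\end{proof}

\subsection{Partial DSOs}

For a class $\cP$ of walks, let $d_\cP(u,v,F)$ be the least length of a $u$-$v$ walk in $\cP$ that avoids $F$, or $\infty$ if there is none.

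\begin{definition}
A \emph{$(\cP,g,R)$-oracle} receives $u,v$ and a set $F$ of at most $g$ edges. It returns a $u$-$v$ walk that avoids $F$, has length at most $d_\cP(u,v,F)$, and is given as at most $R$ pieces. If $d_\cP(u,v,F)=\infty$, it may return nothing.
\end{definition}

The returned walk need not belong to $\cP$, and it need not be shortest in $G-F$.

\section{Technical Overview}\label{sec:overview}

\subsection{Ideas of the query algorithm}

We start from an observation of Duan and Ren~\cite{DR22}. Let $H$ be a set of $f$ edges whose removal maximizes the $x$-$y$ distance, and let $\lambda$ be that distance. For any $F$ with $|F|\le f$, the replacement path either has length $\lambda$ or uses an edge of $H$. In the second case we can guess this edge and recurse on both sides. For the recursion to end quickly, $H$ must stay away from $x$ and $y$. Duan and Ren use failure-free subtrees for this, and Dey and Gupta~\cite{DG24} also use failure-free balls.

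We give each vertex a small family of sets called \emph{regions}. For any $F$, a walk of constant rank divides into $O(1)$ intervals, each contained in a failure-free region of every one of its vertices. For each pair of regions of $x$ and $y$, we store a set $H$ with no edge inside either region. Each recursive step then loses an interval on both sides, so the depth is constant. The construction of regions does not depend on the ratio between edge weights.

\subsection{Ideas of the preprocessing algorithm}

\paragraph{Replacing the maximizer.}
We let $H$ be larger than $f$, though still of constant size. We need every low-rank walk avoiding $H$ to have length at least $\lambda$. We also need a few walks of length at most $\lambda$ that no $f$ failures can all destroy. Both are found by iterative reweighting, in the manner of Clarkson~\cite{Cla95} and Br\"onnimann and Goodrich~\cite{BG95}. Since two pieces meet in one subpath, $O(1)$ edges suffice to force a low-rank walk to have small load. The procedure makes only $O(\log n)$ queries to a slower oracle.

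\paragraph{Breaking the circularity.}
Thus a slow oracle yields a fast one after $O(n^{2+\delta})$ queries. For one failure, such a conversion was extracted from~\cite{BK09} by Ren~\cite{Ren22}, who applied it repeatedly to paths with more and more edges. Our difficulty is that the slow oracle must tolerate more failures than the fast one. We therefore use partial DSOs and arrange that only $O(\log f)$ conversions are needed. The first oracle handles walks with few edges by $(\min,+)$-products. Each later one joins two answers of its predecessor at a vertex of a hitting set.

\section{Failure-Free Regions}\label{sec:regions}

Fix a constant integer $k\ge1$ and let $K=\lfloor n^{1/k}\rfloor+1$, so that $K^k>n$. We first separate a shortest path from a single vertex $z$, which will be an endpoint of a failed edge.

\begin{theorem}\label{thm:separate}
In $\tO(n^2K^2)$ time we can compute a family $\cS(x)$ of $\tO(K^2)$ vertex sets for each vertex $x$, and a nonempty list $\cS(x,z)\subseteq\cS(x)$ of at most $k+1$ sets for each pair $x,z$, such that:
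\begin{enumerate}
\item[(a)] $\cS(z,z)=\{\{z\}\}$, and for $x\ne z$ no set in $\cS(x,z)$ contains $z$.
\item[(b)] For every $z$, every shortest path can be divided into $O(k^2)$ intervals so that, for each interval $J$ and each $x\in J$, some set in $\cS(x,z)$ contains $J$.
\end{enumerate}
\end{theorem}

We will use the following fact twice. Let $q$ be a vertex of a shortest path that is closest to some vertex $o$. If $w$ lies between $q$ and $w'$ on the path, then
\begin{equation}\label{eq:monotone}
d(o,w)\le d(o,q)+d(q,w')\le 2d(o,q)+d(o,w')\le 3d(o,w').
\end{equation}

\subsection{Landmarks}

We use a standard greedy packing of balls, as in the density nets of~\cite{CDG06}. For $0\le i\le k$, let $\Delta_i(v)$ be the least $\rho$ with $|\Ball(v,\rho)|\ge K^i$, or $\infty$ if $K^i>n$. Thus $\Delta_0(v)=0$, $\Delta_k(v)=\infty$, and $\Delta_i(v)\le\Delta_i(x)+d(v,x)$.

For each $i$ with $K^i\le n$, consider the balls $B_i(v)=\Ball(v,\Delta_i(v))$ in nondecreasing order of radius. Select a ball if it is disjoint from those selected before. Every $B_i(v)$ meets a selected ball of no larger radius; call its center $o_i(v)$. Then $d(v,o_i(v))\le2\Delta_i(v)$.

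The center $o$ of a selected ball $B_i(o)$ is a \emph{landmark} of $x$ if every vertex of $B_i(o)$ has distance less than $\Delta_{i+1}(x)$ from $x$.

\begin{lemma}\label{lem:landmark}
Each vertex has at most $kK$ landmarks. If $3\Delta_i(v)+2d(v,x)<\Delta_{i+1}(v)$, then $o_i(v)$ is a landmark of $x$.
\end{lemma}
\begin{proof}
Fewer than $K^{i+1}$ vertices have distance less than $\Delta_{i+1}(x)$ from $x$. The selected balls of level $i$ are disjoint and have at least $K^i$ vertices each, which proves the first claim. For the second, every vertex of $B_i(o_i(v))$ is within $3\Delta_i(v)$ of $v$. Its distance from $x$ is therefore at most $3\Delta_i(v)+d(v,x)<\Delta_{i+1}(v)-d(v,x)\le\Delta_{i+1}(x)$.
\end{proof}

\subsection{Rounding the Radii}

With real weights we cannot afford a radius at every scale. The next lemma chooses the radii for $x$ relative to its own position in the order of distances from a landmark.

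\begin{lemma}\label{lem:round}
For all vertices $o,x$ there is a set $\Rad(o,x)$ of $O(K\log n)$ numbers with the following property. Let $I$ be a shortest path, and let $\alpha$ and $\beta$ be the minimum and maximum of $d(o,\cdot)$ on $I$. Then $I$ can be divided into at most $4k$ intervals so that, for each interval $J$ and each $x\in J$, there are $\rho^-,\rho^+\in\Rad(o,x)$ with
\[
\alpha/3\le\rho^-\le d(o,w)\le\rho^+\le3\beta\qquad\text{for all }w\in J.
\]
\end{lemma}
\begin{proof}
Group the distances from $o$ as follows. Take the least ungrouped distance $a$, put all distances in $[a,3a]$ into the next group, and repeat. Let $c(w)$ be the number of the group of $d(o,w)$. Every distance in group $c(w')+2$ or later exceeds three times the first distance of group $c(w')+1$. Hence
\begin{equation}\label{eq:groups}
d(o,w)\le3d(o,w')\quad\Longrightarrow\quad c(w)\le c(w')+1.
\end{equation}

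Let $M$ be the set of numbers $a2^b\le n$ with integers $0\le a<4K$ and $b\ge0$. For every integer $0\le p\le n$, there is $p'\in M$ with
\begin{equation}\label{eq:float}
0\le p-p'<(p+1)/(2K).
\end{equation}
Indeed, take $p'=p$ if $p<4K$. Otherwise take $p'=2^b\lfloor p/2^b\rfloor$, where $2K\le\lfloor p/2^b\rfloor<4K$. Define $\Rad(o,x)$ to contain the least and the greatest distance of each existing group numbered $c(x)\pm p'$, for $p'\in M$.

Let $c^-$ and $c^+$ be the minimum and maximum of $c$ on $I$, and put
\[
a^+(w)=c^+-c(w)+1,\qquad a^-(w)=c(w)-c^-+1.
\]
Let $q$ be a vertex of $I$ closest to $o$. Divide $I$ into two halves at $q$, giving $q$ to either one. Let $\hat c(w)$ be the maximum of $c$ on the subpath from $q$ to $w$. By \eqref{eq:monotone} and \eqref{eq:groups}, $c(w)\le\hat c(w)\le c(w)+1$. Define $\hat a^\pm$ like $a^\pm$, with $\hat c(w)$ in place of $c(w)$. These are integers in $[1,n]$, they are monotone on each half, and they satisfy $\hat a^+\le a^+\le2\hat a^+$ and $a^-\le\hat a^-\le2a^-$.

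Divide each half wherever $\lfloor\log_K\hat a^+\rfloor$ or $\lfloor\log_K\hat a^-\rfloor$ changes. This gives at most $4k$ intervals. For $x,w$ in the same interval $J$, we have $a^+(x)<2Ka^+(w)$ and $a^-(x)<2Ka^-(w)$.

Fix $x\in J$ and apply \eqref{eq:float} to $p=c^+-c(x)$. For every $w\in J$ we get $p-p'<a^+(x)/(2K)<a^+(w)$, and so $c(w)\le c(x)+p'\le c^+$. Let $\rho^+$ be the greatest distance in group $c(x)+p'$. Likewise, $p=c(x)-c^-$ gives $p'$ with $c^-\le c(x)-p'\le c(w)$ for all $w\in J$, and we let $\rho^-$ be the least distance in group $c(x)-p'$. Distances in one group differ by a factor of at most 3, so $\rho^+\le3\beta$ and $\rho^-\ge\alpha/3$.
\end{proof}

\subsection{One Failed Edge}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
The family $\cS(x)$ consists of:
\begin{itemize}
\item the balls $\Ball(x,\Delta_i(x))$ of finite radius, including $\{x\}$;
\item for each landmark $o$ of $x$ and each $\rho\in\Rad(o,x)$, the ball $\Ball(x,2\rho)$ and the \emph{exterior} $\{w:d(o,w)\ge\rho\}$ with center $o$.
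\end{itemize}
It has $\tO(K^2)$ members. For $x\ne z$, the list $\cS(x,z)$ contains the largest ball of $\cS(x)$ that excludes $z$. For each $i$, it also contains the largest exterior in $\cS(x)$ with center $o_i(z)$ that excludes $z$, if there is one. We set $\cS(z,z)=\{\{z\}\}$. This gives (a). Sorting, packing and finding the landmarks take $\tO(n^2)$ time, and scanning $\cS(x)$ for each pair $x,z$ takes $\tO(n^2K^2)$ time in total.

We prove (b). If the path contains $z$, make $\{z\}$ an interval and treat the two remaining parts separately. So assume it does not. Divide it into two halves at a vertex $q$ closest to $z$. Let $D(w)$ be the maximum of $d(z,\cdot)$ on the subpath from $q$ to $w$. It is positive and monotone on each half, and $D(w)/3\le d(z,w)\le D(w)$ by~\eqref{eq:monotone}.

Divide each half wherever the outcome of one of the comparisons $D(w)\le24\Delta_i(z)$ or $D(w)\le\Delta_i(z)/3$ changes. This gives $O(k)$ parts. For a part $I$, let $i$ be the largest index with $24\Delta_i(z)<D(w)$ on $I$. It exists and is less than $k$. One of two cases holds throughout $I$.

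\medskip\noindent\textbf{CASE 1:} $24\Delta_i(z)<D(w)\le\Delta_{i+1}(z)/3$.

Let $o=o_i(z)$. For all $w\in I$ we have $3\Delta_i(z)+2d(z,w)<3D(w)\le\Delta_{i+1}(z)$, so $o$ is a landmark of $w$ by Lemma~\ref{lem:landmark}. Moreover,
\[
d(o,w)\ge D(w)/3-2\Delta_i(z)>6\Delta_i(z)\ge3d(o,z).
\]
Apply Lemma~\ref{lem:round} to $I$ and $o$. For each resulting interval $J$ and each $x\in J$, we have $\rho^->d(o,z)$. The exterior with center $o$ and radius $\rho^-$ therefore belongs to $\cS(x)$, contains $J$, and excludes $z$. The exterior with center $o$ in $\cS(x,z)$ is at least as large.

\medskip\noindent\textbf{CASE 2:} $\Delta_{i+1}(z)/3<D(w)\le24\Delta_{i+1}(z)$.

Let $\ell=\Delta_{i+1}(z)/270$, which is positive and finite. Every vertex of $I$ has distance more than $30\ell$ from $z$. Since $I$ is a shortest path, $|I|\le48\Delta_{i+1}(z)$. So $I$ can be divided into $O(1)$ subpaths of length at most $\ell$. Consider one of them, $I'$. Fix $v\in I'$ and let $j$ be the largest index with $\Delta_j(v)\le2\ell$.
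\begin{itemize}
\item If $\Delta_{j+1}(v)\le8\ell$, then $\ell<\Delta_{j+1}(x)\le9\ell$ for all $x\in I'$. Thus $\Ball(x,\Delta_{j+1}(x))$ contains $I'$ and excludes $z$, and we keep $I'$ as one interval.
\item Otherwise $3\Delta_j(v)+2d(v,x)\le8\ell<\Delta_{j+1}(v)$ for all $x\in I'$. So $o=o_j(v)$ is a landmark of every such $x$, and $d(o,x)\le5\ell$. Apply Lemma~\ref{lem:round} to $I'$ and $o$. For each resulting interval $J$ and each $x\in J$, the ball $\Ball(x,2\rho^+)\in\cS(x)$ contains $J$. It excludes $z$ because $2\rho^+\le30\ell$.
\end{itemize}
In both subcases the ball in $\cS(x,z)$ is at least as large as the one we found.

\medskip
Each of the $O(k)$ parts has been divided into $O(k)$ intervals, which proves (b).
\end{proof}

\subsection{Multiple Failed Edges}

Fix a constant $g\ge1$. A \emph{region} of $x$ is specified by sets $S_1,\dots,S_g\in\cS(x)$, and equals
\[
\{x\}\cup\{w:\text{every vertex of }\pi(x,w)\text{ lies in }S_1\cap\dots\cap S_g\}.
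\]
Each vertex has $\tO(K^{2g})$ regions. For each $x$ and $S\in\cS(x)$, one traversal of $T_x$ finds all $w$ with $\pi(x,w)\subseteq S$. So after $\tO(n^2K^2)$ time, membership in a region can be tested in $O(1)$ time.

Given $F$ with $|F|\le g$, fix vertices $z_1,\dots,z_g$, with repetitions allowed, that include an endpoint of each edge of $F$. Let $\cA(x,F)$ be the list of regions of $x$ with $S_i\in\cS(x,z_i)$ for all $i$. It has at most $(k+1)^g$ members, whose names can be listed in $O(1)$ time.

\begin{lemma}\label{lem:regions}
Let $|F|\le g$.
\begin{enumerate}
\item[(a)] If $A\in\cA(x,F)$ and $w\in A$, then $\pi(x,w)$ avoids $F$.
\item[(b)] A walk made of at most $r$ pieces can be divided into at most $\kappa=O(rgk^2)$ intervals, each within one of these pieces, so that for each interval $J$ and each $x\in J$, some region in $\cA(x,F)$ contains $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
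For (a), assume $w\ne x$. Then no $S_i$ equals $\{x\}$, so $z_i\notin S_i$ for all $i$ by Theorem~\ref{thm:separate}(a). Thus $\pi(x,w)$ contains no $z_i$.

For (b), assign each junction of two pieces to one of them. Divide each canonical piece by the common refinement of the divisions for $z_1,\dots,z_g$ from Theorem~\ref{thm:separate}(b). For an interval $J$ and $x\in J$, choose $S_i\in\cS(x,z_i)$ containing $J$. Since $\pi(x,w)\subseteq J$ for $w\in J$, the resulting region contains $J$. The other pieces are single edges, which we divide into single vertices.
\end{proof}

\section{Certificates}\label{sec:cert}

Let $g,R$ be constants, and suppose we have a $(\cP,32g^3R^3,R)$-oracle with query time $\tau$. Fix vertices $x,y$ and vertex sets $A\ni x$ and $B\ni y$ with $O(1)$-time membership tests. Call $F$ \emph{admissible} if $|F|\le g$ and the paths $\pi(x,a)$ and $\pi(b,y)$ avoid $F$ for all $a\in A$ and $b\in B$.

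\begin{definition}
A \emph{certificate} for $(x,y,A,B)$ consists of an edge set $H$, a number $\lambda\in[0,\infty]$, and a list $\cW$ of $O(\log n)$ walks from $x$ to $y$, each of rank at most $R+2$ and length at most $\lambda$, such that:
\begin{enumerate}
\item[(C1)] $|H|\le32g^3R^3$, and no edge of $H$ has both ends in $A$ or both ends in $B$;
\item[(C2)] $d_\cP(x,y,H)\ge\lambda$;
\item[(C3)] if $\lambda<\infty$, then every admissible $F$ is avoided by some walk in $\cW$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:cert}
After the preprocessing of Section~\ref{sec:prelim}, a certificate for $(x,y,A,B)$ can be computed in $\tO(\tau+n^{2/3})$ time.
\end{theorem}

\subsection{The Algorithm}

Every edge $e$ has an integer \emph{load} $\mu(e)$, initially 1, which we store implicitly. The load of a path is the sum over its edges. We maintain an integer $\Phi\ge\mu(E)$, initially $n^2$. Let $q=2gR$.

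There are $T=8g\lceil\log n\rceil$ rounds. Each round starts with $H=\emptyset$ and $\theta=\Phi/(2q^2)$, and proceeds as follows.

\begin{enumerate}
\item Query the oracle on $(x,y,H)$. If it returns nothing, output $(H,\infty,\emptyset)$ and stop. Otherwise let $W$ be the returned walk.

\item Scan each piece of $W$ separately, adding up the loads. Whenever the sum reaches or exceeds $\theta$, \emph{mark} the current edge and reset the sum to zero.

\item The \emph{checkpoints} are the first and last positions of $W$ and the two positions at the ends of each marked edge. Let $a$ be the last checkpoint whose vertex is in $A$. Let $b$ be the first checkpoint, at or after $a$, whose vertex is in $B$. Both exist, since $x\in A$ and $y\in B$. The subwalk $W[a,b]$ is the \emph{core}. It inherits at most $R$ pieces from $W$.

\item If some piece $Q$ of the core has $\mu(Q)>\Phi/q$, \emph{reject} one such piece: add its marked edges to $H$ and return to Step 1.

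\item Otherwise \emph{accept} the core. Append $\pi(x,a)\circ W[a,b]\circ\pi(b,y)$ to $\cW$. Double the load of every edge that occurs in the core, increase $\Phi$ by $\lfloor\Phi/(2g)\rfloor$, and end the round.
\end{enumerate}

After $T$ rounds, let $\lambda$ be the greatest length of a walk in $\cW$. Output $\lambda$, $\cW$, and the final set $H$ of the round that produced this walk.

\subsection{Proof of Theorem~\ref{thm:cert}}

The edges of an accepted core have integer total load at most $R\Phi/q=\Phi/(2g)$. So $\mu(E)\le\Phi$ always holds. A piece has no repeated edge, so it receives at most $\Phi/\theta=2q^2$ marks. Any subpath of it without marks has load less than $\theta$.

\begin{lemma}\label{lem:reject}
Each round has fewer than $2q$ rejections, and always $|H|\le4q^3=32g^3R^3$.
\end{lemma}
\begin{proof}
Each rejection adds at most $2q^2$ edges to $H$, so the first $2q$ queries of a round are within the capacity of the oracle. Suppose they lead to rejected pieces $Q_1,\dots,Q_{2q}$. For $i<j$, the piece $Q_j$ avoids the marked edges of $Q_i$. By Lemma~\ref{lem:intersect}, their common edges form one subpath of $Q_i$, so these edges have load less than $\theta$. Loads do not change during a round, and therefore
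\[
\Phi\ge\sum_i\mu(Q_i)-\sum_{i<j}\mu(Q_i\cap Q_j)>2q\cdot\frac{\Phi}{q}-2q^2\theta=\Phi,
\]
a contradiction.
\end{proof}

\paragraph{Correctness.}
Consider a marked edge of a core. Its later end is a checkpoint after $a$, so it is not in $A$. Its earlier end is a checkpoint at or after $a$ and before $b$, so it is not in $B$. With Lemma~\ref{lem:reject}, this proves (C1).

If the oracle returns nothing, then $d_\cP(x,y,H)=\infty$ and we are done. Otherwise, each walk appended in Step 5 has rank at most $R+2$. Its length is at most $|W|\le d_\cP(x,y,H)$, where $H$ is the final set of its round. This proves (C2).

For (C3), suppose an admissible $F$ meets all $T$ walks of $\cW$. By admissibility it meets each of them in the core. Some edge of $F$ then has its load doubled at least $T/g$ times, so
\[
2^{T/g}\le\Phi\le n^2\Bigl(1+\frac1{2g}\Bigr)^T\le n^2e^{T/(2g)}.
\]
But $2/\sqrt e>2^{1/4}$, which gives $(2/\sqrt e)^{T/g}>2^{2\lceil\log n\rceil}\ge n^2$, a contradiction.

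\paragraph{Time Analysis.}
There are $O(\log n)$ oracle queries. The load of an edge is $2^c$, where $c$ is the number of accepted cores containing it. For each piece of $W$, we locate its intersections with the $O(\log n)$ pieces of accepted cores by Lemma~\ref{lem:intersect}. This splits it into $O(\log n)$ runs of edges with equal load. The marks and all required sums are then found in polylogarithmic time, as all integers involved are $n^{O(1)}$. The total time is $\tO(\tau+n^{2/3})$. \qed

\section{From Slow Queries to Constant Query Time}\label{sec:speed}

\begin{theorem}\label{thm:speed}
Let $r,g,R$ and $\delta>0$ be constants. Let $\cP$ be a class of walks of rank at most $r$ that is closed under taking subwalks. Suppose we have the preprocessing of Section~\ref{sec:prelim} and a $(\cP,32g^3R^3,R)$-oracle with query time $\tau$. Then in $O(n^{2+\delta}(\tau+n^{2/3}))$ time we can build a $(\cP,g,2r(R+2))$-oracle with $O(n^{2+\delta})$ space and $O(\log n)$ query time, which no longer uses the given oracle. In $O(1)$ time it also returns a number between $d_{G-F}(u,v)$ and $d_\cP(u,v,F)$.
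\end{theorem}

It will be important that the parameters $32g^3R^3$ and $2r(R+2)$ do not depend on $\delta$.

\subsection{Preprocessing}

Build the regions of Section~\ref{sec:regions} with $k=\lceil8g/\delta\rceil$. For all $x,y$, all regions $A$ of $x$, and all regions $B$ of $y$, compute a certificate by Theorem~\ref{thm:cert}. Store the certificates in an array indexed by $x$, $y$ and the names of the regions. Their number is $\tO(n^2K^{4g})=\tO(n^{2+\delta/2})$, which gives the claimed time and space. We also keep the lists $\cS(x,z)$, the trees $T_x$, and the adjacency and distance matrices.

\subsection{Answering Queries}

Given $(u,v,F)$, call the certificate for $(x,y,A,B)$ \emph{active} if $A\in\cA(x,F)$ and $B\in\cA(y,F)$. By Lemma~\ref{lem:regions}(a), $F$ is admissible for every active certificate.

Let $X_0=\{u,v\}$. Obtain $X_{i+1}$ from $X_i$ by adding the endpoints of all edges of $H$, for every active certificate with $x,y\in X_i$. Let $X=X_\kappa$, where $\kappa$ is the constant in Lemma~\ref{lem:regions}(b). For all $x,y\in X$, create the following \emph{links} from $x$ to $y$:
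\begin{itemize}
\item a link of length $|Q|$ for each of the at most two pieces $Q$ from $x$ to $y$ that avoids $F$;
\item a link of length $\lambda$ for each active certificate for $x,y$ with $\lambda<\infty$.
\end{itemize}
Return the least total length of a sequence of at most $2r$ links from $u$ to $v$, or $\infty$ if there is none. Each pair has $O(1)$ active certificates and each $H$ has $O(1)$ edges. So $|X|=O(1)$, and the computation takes $O(1)$ time.

To return a walk, replace each certificate link of the best sequence by a walk of its list $\cW$ that avoids $F$. Such a walk exists by (C3), and scanning the list takes $O(\log n)$ time. The result avoids $F$, has at most $2r(R+2)$ pieces, and is no longer than the returned number. In particular, this number is at least $d_{G-F}(u,v)$. The next lemma completes the proof of Theorem~\ref{thm:speed}.

\begin{lemma}
The returned number is at most $d_\cP(u,v,F)$.
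\end{lemma}
\begin{proof}
Let $P=(p_0,p_1,\dots)$ be a $u$-$v$ walk in $\cP$ that avoids $F$. Fix a decomposition of $P$ into at most $r$ pieces and the division from Lemma~\ref{lem:regions}(b). Number the intervals in order, and let $\sigma(a)$ be the number of the interval containing position $a$.

Call a subwalk $P[a,b]$ \emph{good} if $p_a,p_b\in X$ and either it lies within one of the pieces, or there is a link from $p_a$ to $p_b$ of length at most $|P[a,b]|$. We claim:
\begin{quote}
If $a\le b$, $p_a,p_b\in X_i$, and $i+\sigma(b)-\sigma(a)\le\kappa$, then $P[a,b]$ is a concatenation of good subwalks.
\end{quote}

We use induction on $\sigma(b)-\sigma(a)$. If it is zero, $P[a,b]$ lies within one piece. Otherwise $i<\kappa$. Choose $A\in\cA(p_a,F)$ containing interval $\sigma(a)$ and $B\in\cA(p_b,F)$ containing interval $\sigma(b)$. Let $(H,\lambda,\cW)$ be the certificate for $(p_a,p_b,A,B)$, which is active.

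\medskip\noindent\textbf{CASE 1:} $P[a,b]$ avoids $H$.

Since $P[a,b]\in\cP$, (C2) gives $\lambda\le|P[a,b]|$. So $P[a,b]$ is good.

\medskip\noindent\textbf{CASE 2:} $(p_c,p_{c+1})\in H$ for some $a\le c<b$.

Both ends of this edge are in $X_{i+1}$, so the edge is a good subwalk. By (C1) they are not both in $A$, so $\sigma(c+1)>\sigma(a)$. They are not both in $B$, so $\sigma(c)<\sigma(b)$. The induction hypothesis, with $i+1$, applies to $P[a,c]$ and $P[c+1,b]$. This proves the claim.

\medskip
Apply the claim to all of $P$ with $i=0$, and discard subwalks without edges. A good subwalk that is not within one piece has a junction of pieces in its interior, so there are at most $r-1$ of these. The good subwalks within any one piece are consecutive. Together they form a piece that avoids $F$ and has both ends in $X$, which is a single link. We obtain at most $2r-1$ links of total length at most $|P|$.
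\end{proof}

\section{The $f$-Failure DSO}\label{sec:final}

Let $r=2f+1$, let $L$ be a parameter, and let $C$ be an $L$-hitting set of size $\tO(n/L)$. Define classes of walks as follows.
\begin{itemize}
\item $\cP_0$ consists of all pieces and all walks of rank at most $r$ with at most $rL$ edges.
\item $\cP_{j+1}$ consists of $\cP_j$ and all walks of rank at most $r$ obtained by joining two walks of $\cP_j$ at a vertex of $C$.
\end{itemize}
By induction, every class is closed under taking subwalks. Let $h=\lceil\log(2r+1)\rceil$.

\begin{lemma}\label{lem:all}
Every walk of rank at most $r$ belongs to $\cP_h$.
\end{lemma}
\begin{proof}
Cut the walk at the first and last vertex of $C$ on each piece that meets $C$. This gives at most $2r+1$ parts, joined at vertices of $C$. A part either lies within one piece or, because $C$ is an $L$-hitting set, takes at most $L$ edges from each piece. So every part is in $\cP_0$. Join adjacent parts in pairs, $h$ times. Each intermediate walk is a subwalk of the original, so it has rank at most $r$.
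\end{proof}

\subsection{Walks with Few Edges}

We use a replacement path covering~\cite{WY13}, made deterministic by hashing as in~\cite{KP21}.

\begin{lemma}\label{lem:base}
For every constant $g$, a $(\cP_0,g,r)$-oracle with query time $\tO(L)$ can be built in $\tO(L^{g+1}n^{3-\gamma})$ time.
\end{lemma}
\begin{proof}
Number the edges by distinct nonnegative integers less than $n^2$. Take the first $2grL\lceil\log n\rceil+1$ primes, each of which is $\tO(L)$. For each such prime $p$ and each set $\Gamma$ of at most $g$ residues modulo $p$, let $G_{p,\Gamma}$ be $G$ without the edges whose residues are in $\Gamma$. There are $\tO(L^{g+1})$ such graphs.

For each of them, form the matrix whose $(a,b)$ entry is the least length of an $a$-$b$ piece of $G$ contained in $G_{p,\Gamma}$. This takes $O(n^2)$ time by traversing the trees $T_a$. Its $r$-th $(\min,+)$-power, computed with witnesses, gives for every pair a shortest walk of rank at most $r$ contained in $G_{p,\Gamma}$.

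On a query $(u,v,F)$, we look up the $u$-$v$ walk of $G_{p,\Gamma}$ for each $p$, where $\Gamma$ is the set of residues of $F$. We also consider the $u$-$v$ pieces that avoid $F$. All these candidates avoid $F$, and we return the shortest.

Let $P$ be a walk of rank at most $r$ with at most $rL$ edges that avoids $F$. There are at most $grL$ differences between the number of an edge of $P$ and the number of an edge of $F$. Each is nonzero and has at most $2\log n$ prime factors. So one of our primes divides none of them, and the graph examined for that prime contains $P$.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define the ranks forward and the numbers of failures backward:
\[
R_0=r,\quad R_{j+1}=4r(R_j+2);\qquad g_h=f,\quad g_{j-1}=32g_j^3R_j^3\quad(j=h,\dots,0).
\]
These constants depend only on $f$. Let $\eta=\gamma/(g_{-1}+2)$ and $L=\lceil n^\eta\rceil$. Note that $\eta\le1/3$. We may assume $\delta\le\eta/2$, since decreasing $\delta$ only strengthens the theorem.

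Lemma~\ref{lem:base} gives a $(\cP_0,g_{-1},R_0)$-oracle. For $j=0,\dots,h$, do the following.
\begin{itemize}
\item Apply Theorem~\ref{thm:speed} to the current $(\cP_j,g_{j-1},R_j)$-oracle. This gives a $(\cP_j,g_j,2r(R_j+2))$-oracle $\mathcal O_j$ with query time $O(\log n)$.
\item If $j<h$, define the next oracle as follows. On $(u,v,F)$, take the answer of $\mathcal O_j$ and, for every $c\in C$, the concatenation of its answers on $(u,c,F)$ and $(c,v,F)$. Return the shortest walk obtained. By the definition of $\cP_{j+1}$, this is a $(\cP_{j+1},g_j,R_{j+1})$-oracle. Its query time is $\tO(n/L)$.
\end{itemize}
At the end we keep only $\mathcal O_h$, which takes $O(n^{2+\delta})$ space.

\paragraph{Correctness.}
For $|F|\le f$, Corollary~\ref{cor:rank} and Lemma~\ref{lem:all} give $d_{\cP_h}(u,v,F)=d_{G-F}(u,v)$. So the number that $\mathcal O_h$ returns in $O(1)$ time is the exact distance. The walk that it returns in $O(\log n)$ time is a replacement path, and parent pointers expand its pieces in $O(1)$ time per edge.

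\paragraph{Time Analysis.}
Section~\ref{sec:prelim} and the set $C$ take $\tO(n^{3-\gamma}+n^{8/3}+n^2L)$ time. Lemma~\ref{lem:base} takes $\tO(L^{g_{-1}+1}n^{3-\gamma})=\tO(n^{3-\eta})$ time. In each of the $h+1$ applications of Theorem~\ref{thm:speed}, we have $\tau=\tO(L+n/L)=\tO(n^{1-\eta})$, so each takes $\tO(n^{3-\eta+\delta})$ time. The total is $\tO(n^{3-\eta/2})$, and we can take $\epsilon=\eta/3$.
\end{proof}

With the textbook $(\min,+)$-product, take $L=1$ and $C=V$. Then Lemma~\ref{lem:base} costs $\tO(n^3)$ time and $\tau=\tO(n)$. This gives the $O(n^{3+\delta})$ construction mentioned in the introduction, for every constant $\delta>0$.

\subsection{Replacement Paths}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Start with $F=\emptyset$. For each set $F$ that we reach, query the $s$-$t$ distance. If $|F|<f$ and the distance is finite, also retrieve a replacement path, and recurse on $F\cup\{e\}$ for each of its edges $e$. If the paths have at most $\ell$ edges, we make $O(\ell^f)$ distance queries and $O(\ell^{f-1})$ path queries. The total time is
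\[
O\bigl(n^{3-\epsilon}+\ell^f+\ell^{f-1}\log n\bigr)=O(n^{3-\epsilon}+\ell^f).
\]
Since $\ell<n$, this is $O(n^3)$ for $f=3$. For the single-source problem, build one oracle with $f=2$ and spend $O(n^2)$ time on each target.
\end{proof}

\paragraph{Extension to directed acyclic graphs.}
A standard reweighting extends Theorem~\ref{thm:main} to acyclic graphs with arbitrary real weights $w$. Number the vertices in topological order and choose $N>2\sum_e|w(e)|$. Replace each arc $(i,j)$ by an undirected edge of positive weight $(j-i)N+w(i,j)$. For $u<v$, a directed $u$-$v$ path gains exactly $(v-u)N$ and has new length less than $(v-u+1)N$. Every other $u$-$v$ path has new length more than $(v-u+1)N$. So the undirected distance determines the directed one under any failures.

\section{Directed 3FRP in Cubic Time}\label{sec:directed}

Here $G$ is a simple directed graph without negative cycles. The tables and the recursion in this section are those of Harada \textcircled{r} Terao~\cite{HT26}. They eliminate vertices one at a time, and our only change is to eliminate them in batches.

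Let $X\subseteq V$, let $x\ne y$ be in $X$, and let $e$ be an edge leaving $x$. Let $w_X(e,y)$ be the least length of an $x$-$y$ walk that starts with $e$ and has no interior vertex in $X$. A \emph{table for $X$} stores, for each pair $(x,y)$, four edges with the least finite values $w_X(e,y)$, together with these values. If fewer than four values are finite, it stores them all.

Suppose $|F|\le3$ and $X$ contains the tails of $F$. A walk as above can meet $F$ only in its first edge. Give each arc $(x,y)$ on $X$ the least stored value of an edge outside $F$. Cutting paths at their vertices in $X$ shows that distances in this graph equal distances in $G-F$.

\begin{lemma}\label{lem:batch}
Given a table for $X$ with $|X|=N$, a table for any $Y\subseteq X$ can be computed in $O(N^{3-\gamma/2})$ time.
\end{lemma}
\begin{proof}
Give each arc on $X$ its least stored value, delete the arcs leaving vertices of $Y$, and compute the distance matrix $D$ by repeated squaring. Let $x\ne y$ be in $Y$ and let $e$ leave $x$. Cutting a walk at its first return to $X$ gives
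\[
w_Y(e,y)=\min_{c\in X\setminus\{x\}}\{w_X(e,c)+D(c,y)\}.
\]
Let $w'(e,y)\ge w_Y(e,y)$ be the same minimum, restricted to those $c$ for which $e$ is stored at $(x,c)$. If $w'(e,y)>w_Y(e,y)$, then $e$ is not stored at $(x,c)$ for an optimal $c$. The four edges $e'$ stored there satisfy $w'(e',y)\le w_Y(e,y)$. Consequently, any four edges with the least finite values of $w'$ (or all of them, if there are fewer) have $w'=w_Y$ and form a valid entry for $(x,y)$.

To find them, renumber the at most $4N^2$ stored edges with $O(\log N)$ bits. Define a \emph{class} of edges by prescribing at most three bits, so there are $O(\log^3N)$ classes. For each class, form the matrix of least stored values within the class, and multiply it by $D$ with witnesses. This gives, for every $(x,y)$, an edge of the class that minimizes $w'$.

Given at most three chosen edges and one other edge $e$, some class contains $e$ and none of the chosen edges. So for each pair we can choose the edges one at a time, taking the best answer among the classes that exclude the earlier choices. The total time is $N^{3-\gamma}\log^{O(1)}N$.
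\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Pad $n$ to a power of two and halve $V$ recursively, so that level $j$ has $2^j$ blocks of size $n/2^j$. For every triple $(V_1,V_2,V_3)$ of blocks on one level, compute a table for $\{s,t\}\cup V_1\cup V_2\cup V_3$. On level 0 this is the adjacency matrix. Every other table is obtained from that of the triple of parent blocks by Lemma~\ref{lem:batch}. The total time is
\[
\sum_{j=0}^{\log n}8^j\cdot O\bigl((n/2^j)^{3-\gamma/2}\bigr)=O\Bigl(n^3\sum_{j=0}^{\log n}(2^j/n)^{\gamma/2}\Bigr)=O(n^3).
\]
For every $F$ with $|F|\le3$, the last level has a table on at most five vertices that include $s$, $t$ and the tails of $F$. It gives the $s$-$t$ distance in $G-F$ in $O(1)$ time.

It remains to list the $O(n^3)$ relevant sets $F$. This needs $O(n^2)$ replacement paths under at most two failures. The $O(n^3)$-time 2FRP algorithm of~\cite{HT26} reports each of them in $O(n)$ time (Theorem 1 and the remark after Corollary 4 there).
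\end{proof}

\end{document}
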